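\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Main Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newtheorem*{CorD}{Corollary D}
\newtheorem*{ThmE}{Theorem E}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Unsolvable Membership Problems in Groups that Split}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the one-relator group $\langle a,s\mid [a,s^{-2}as^2]\rangle$ has a
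finitely generated subgroup with unsolvable membership problem. The same holds
for an explicit hyperbolic one-relator group. Both groups are free-by-cyclic, and
neither is effectively coherent. The proof combines fibers of the vertex group of
a splitting so that the cosets of the resulting subgroup carry out a computation.
We also deduce that a right-angled Artin group has solvable subgroup membership
problem exactly when its graph is chordal, and that the problem is unsolvable in
the braid group $B_4$ and in every arithmetic lattice of $\Isom(\HH^4)$.
\end{abstract}

\maketitle

This paper gives a negative solution to the subgroup membership problem for
one-relator groups, for free-by-cyclic groups, and for hyperbolic $4$-manifold
groups. All three come from one construction, which produces a subgroup of a
graph of groups whose intersections with the vertex groups are fibers.

A subset of a finitely generated (f.g.) group has \emph{solvable membership
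problem} if the set of words representing its elements is recursive. We call a
f.g.\ group \emph{wild} if some f.g.\ subgroup has unsolvable membership problem.
Mihailova showed that $F_2\times F_2$ is wild \cite{Mih}, and Rips constructed
wild hyperbolic groups \cite{Rips}. Both arguments pull back the word problem of
a quotient, and both produce subgroups that are not finitely presented.

By the tameness and covering theorems, a f.g.\ subgroup of a closed hyperbolic
$3$-manifold group is quasiconvex or a virtual fiber, and in either case its
membership problem is solvable. More generally, Friedl and Wilton showed that no
compact $3$-manifold group is wild \cite{FW}. Bigdely and Wise proved, under
hypotheses on the edge groups, that a subgroup assembled from finitely many
relatively quasiconvex subgroups of the vertex groups is relatively quasiconvex.
They deduced local relative quasiconvexity for groups that have a small hierarchy
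and are hyperbolic relative to Noetherian subgroups, and they proposed approaching
tameness through hierarchies \cite{BW}. We study the other branch of the tameness
dichotomy, where the pieces being assembled are fibers.

\begin{defn}[Flexible]\label{def:flexible}
Let $V$ be a f.g.\ group with subgroups $A,B$, and let $\alpha\colon A\to\Z$ and
$\beta\colon B\to\Z$ be nonzero homomorphisms. The triple $(V,\alpha,\beta)$ is
\emph{flexible} if there is $\epsilon>0$ with the following property. For all
positive integers $p,q$ with $|\log(p/q)|<\epsilon$, there is a homomorphism
$\chi_{p,q}\colon V\to\Z$ with f.g.\ kernel such that
\[\chi_{p,q}|_A=q\alpha\qquad\text{and}\qquad \chi_{p,q}|_B=p\beta .\]
\end{defn}

The simplest example is $V=\Z^2$, with $A$ and $B$ the two factors and $\alpha$
and $\beta$ the identity maps. Our criterion (proven as Theorem~\ref{thm:main})
reads:

\begin{ThmA}[Combining Fibers]
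Let $(V,\alpha,\beta)$ be flexible, and let $C\le G$ be one of the following:
\begin{enumerate}[(a)]
\item $G=\langle V,t\mid t^{-1}at=\theta(a),\ a\in A\rangle$ and
$C=\langle t\rangle$, where $\theta\colon A\to B$ is an isomorphism with
$\beta\circ\theta=\alpha$;
\item $G=\langle V,x,y\mid [x,A]=[y,B]=1\rangle$ and $C=\langle x,y\rangle$;
\item $G=\langle V,x,y\mid [x,A]=[y,B]=x^2=y^2=1\rangle$ and
$C=\langle x,y\rangle$.
\end{enumerate}
Then the double of $G$ along $C$ is wild.
\end{ThmA}

Magnus solved the word problem for one-relator groups in 1932 by deciding
membership in the subgroups generated by subsets of the generators. Whether
membership is decidable for all f.g.\ subgroups is a longstanding problem, for
which we refer to the survey \cite{LNB}. Gray showed that membership in f.g.\
sub\emph{monoids} can be unsolvable \cite{Gray}. For free-by-cyclic groups, the
closest earlier results are the subgroups of Ackermannian distortion found by
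Dison and Riley \cite{DR}, and in the hyperbolic case by Brady, Dison and Riley
\cite{BDR}. Those subgroups still have solvable membership problem.

Free-by-cyclic groups are coherent by work of Feighn and Handel \cite{FH}. A group
is \emph{effectively coherent} if an algorithm computes a finite presentation for
the subgroup generated by any given finite set. Linton \cite{Lin} records as open
the membership problem for mapping tori of f.g.\ free groups, their effective
coherence, and the effective coherence of one-relator groups. The following
(proven as Theorem~\ref{thm:onerel} and Corollary~\ref{cor:effective}) answers all
of these questions.

\begin{ThmB}[Wild One-Relator Groups]
Write $b=s^{-2}as^2$ and $e=b^{-1}ab$, and let
\[K=\langle a,s\mid ab=ba\rangle,\qquad \Gamma=\langle a,s\mid ae^3=ea^3\rangle .\]
Both groups are \{f.g.\ free\}-by-$\Z$, and $\Gamma$ is hyperbolic. Each contains
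a f.g.\ free subgroup with unsolvable membership problem, and neither is
effectively coherent.
\end{ThmB}

In particular, the distortion of these subgroups has no recursive upper bound.
The group $K$ is built from abelian groups by two cyclic splittings, so it has a
small hierarchy in the sense of \cite{BW}. Their local quasiconvexity theorem thus
has no algorithmic counterpart once relative hyperbolicity is dropped.

A graph is \emph{chordal} if it has no induced cycle of length at least $4$.
Kapovich, Weidmann and Miasnikov solved the membership problem in right-angled
Artin groups on chordal graphs \cite{KWM}, and Mihailova's theorem covers graphs
with an induced square. Lohrey and Steinberg classified the graphs for which
submonoid membership is solvable \cite{LS}, but for subgroups this left the longer
cycles, beginning with the pentagon. We obtain (as Theorem~\ref{thm:raag}) the
full classification.

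\begin{ThmC}
The right-angled Artin group on a finite graph is wild if and only if the graph is
not chordal.
\end{ThmC}

Makanina showed that the braid group $B_n$ is wild for $n\ge5$ \cite{Mak}, and
Gray and Nyberg-Brodda showed that submonoid membership is unsolvable in $B_4$
\cite{GNB}. Theorem~C settles the remaining case for subgroups.

\begin{CorD}
$B_n$ is wild if and only if $n\ge4$. The group $\Aut(F_2)$ is wild.
\end{CorD}

Our last application (proven as Theorem~\ref{thm:lattice}) shows that the
algorithmic consequence of tameness fails one dimension up. Recall that every
arithmetic lattice in $\Isom(\HH^n)$ is of simplest type when $n$ is even.

\begin{ThmE}
For $n\ge4$, every arithmetic lattice of simplest type in $\Isom(\HH^n)$ is wild.
In particular $\mathrm O(4,1;\Z)$ is wild, and there are closed hyperbolic
$4$-manifolds with wild fundamental group.
\end{ThmE}

These lattices were known to be incoherent, by gluing fibered $3$-manifolds along
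totally geodesic surfaces (see \cite{BM,KPV} together with \cite{Agol}). We borrow
that geometric idea.

{\bf The construction in the simplest case:}
Let $G=\langle a,b,t\mid [a,b]=1,\ t^{-1}at=b\rangle$. Take finitely many copies
of $\Z$, and on the copy indexed by $v$ let $a$ add $q_v$ and let $b$ add $p_v$.
To extend this action to $G$, we match the $a$-orbits with the $b$-orbits. Then
$t$ acts by rules of the form
\[(v,\ q_vn+i)\longmapsto(w,\ p_wn+j).\]
The stabilizer $H$ of a point is f.g., since it splits as a finite graph of cyclic
groups. On the other hand, $t$ is a permutation of Collatz type, and can be made to
run a counter machine. So membership in the double coset $H\langle t\rangle$ can be
unsolvable. Adjoining a square root $s$ of $t$ gives the group $K$, and there
\[g\in H\langle t\rangle\iff gsg^{-1}s^{-1}\in\langle H,sHs^{-1}\rangle .\]

Several ingredients are old. The group $G$ is the $3$-manifold group shown by
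Burns, Karrass and Solitar not to be subgroup separable \cite{BKS}, and subgroups
made from fibers of differing slopes are familiar from the immersed surfaces of
Rubinstein and Wang \cite{RW}. Computation by Collatz-type maps is due to Conway
\cite{Con}, and reversible computation to Bennett \cite{Ben} and, for counter
machines, Morita \cite{Mor}. Counter machines also underlie the negative results
of \cite{LS,Gray}. The relevance of double cosets of edge groups to membership in
a graph of groups is visible in the hypotheses of \cite{KWM}.

\section{Machines with a Nonrecursive Orbit}\label{sec:machines}

Maps and groups act on the right in this section and the next.

\begin{defn}[Machine]
A \emph{machine} consists of a finite set $S$ of \emph{states} and finitely many
\emph{instructions}. An instruction is a map
\[(v,\ qn+i)\longmapsto(w,\ pn+j)\qquad(n\in\Z),\]
where $v,w\in S$ and $p,q,i,j$ are integers with $p,q\ge1$. The instructions are
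required to have pairwise disjoint domains and pairwise disjoint ranges. Their
union is then a partial injection $T$ of $S\times\Z$.

The machine is \emph{graded} if there are positive integers $p_v,q_v$ for $v\in S$
such that every instruction from $v$ to $w$ has $q=q_v$ and $p=p_w$.
\end{defn}

The first lemma is a form of the results of \cite{Con,Ben,Mor}. We give the proof
because we need a single orbit to be nonrecursive.

\begin{lem}\label{lem:orbit}
There are a machine and a point $o\in S\times\Z$ such that $oT^k$ is defined for
all $k\in\Z$, and $\{oT^k:k\in\Z\}$ is not recursive.
\end{lem}

\begin{proof}
A \emph{program} has finitely many counters, each holding a nonnegative integer.
It is a finite directed graph in which each edge is labeled by the identity, an
increment $c^+$, a decrement $c^-$, or one of the tests $[c=0]$ and $[c>0]$. These
are partial injections on tuples of counter values. There is an \emph{entry} vertex
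with no incoming edge and an \emph{exit} vertex with no outgoing edge. The
\emph{reverse} of a program is obtained by reversing the edges and interchanging
$c^+$ with $c^-$.

A program is \emph{deterministic} if each vertex has at most one outgoing edge, or
has exactly two, labeled $[c=0]$ and $[c>0]$ for the same $c$. It is
\emph{reversible} if both it and its reverse are deterministic. Identifying the
exit of one reversible program with the entry of another gives a reversible
program. We use the fact that for each partial recursive function $g$, some
deterministic program takes $(n,0,\dots,0)$ at its entry to $(g(n),0,\dots,0)$ at
its exit whenever $g(n)$ is defined \cite{Minsky}.

\emph{Step 1: Moving, copying and halving.} The program
\[\mathrm{entry}\xrightarrow{[d=0]}\ell\xrightarrow{[c=0]}\mathrm{exit},\qquad
\ell\xrightarrow{[c>0]}\cdot\xrightarrow{c^-}\ell'\xrightarrow{d^+}\cdot
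\xrightarrow{[d>0]}\ell\]
is reversible, and moves the contents of $c$ into an empty counter $d$. By
incrementing a third counter in the loop, and afterwards moving $d$ back to $c$, we
can reversibly copy $c$ into an empty counter.

Now replace the edge leaving $\ell'$ by a path labeled $[c>0],\,c^-,\,d^+$, and add
an edge labeled $[c=0]$ from $\ell'$ to a second exit. Number the exits $0$ and
$1$. This reversible graph takes $(c,d)=(2m+i,0)$ to $(0,m)$ at exit $i$. Reverse
it, and precede each of its two entrances by a move of $c$ to $d$. We obtain a
reversible \emph{merge}, which takes $(m,0)$ at entrance $i$ to $(2m+i,0)$ at its
unique exit.

\emph{Step 2: Removing the history.} Take a deterministic program for $g$. By
inserting identity edges, we may assume that each vertex has at most two incoming
edges. Where there are two, lead them through a merge. All merges use the same two
new counters $c,d$. The resulting program is reversible and computes $g(n)$, though
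it leaves a history in $c$. Follow it by copying $g(n)$ into a new counter, and
then by a copy of its reverse. This reversibly computes
$(n,0)\mapsto(n,g(n))$, with all other counters empty at the start and the end.

Suppose $g$ is injective and $g^{-1}$ is partial recursive. In the same way we
compute $(0,m)\mapsto(g^{-1}(m),m)$. Compose the first program with the reverse of
the second, and then with a move. The result is a reversible program taking
$(n,0,\dots,0)$ to $(g(n),0,\dots,0)$ for each $n$ in the domain of $g$.

\emph{Step 3: The machine.} Let $E\subset\mathbb N$ be recursively enumerable but
not recursive, and let $f\colon\Z\to E$ be a recursive bijection. Apply Step~2 to
the permutation $g\colon f(k)\mapsto f(k+1)$ of $E$, and identify the entry and
exit to a single vertex $v_*$. Let $S$ be the vertex set.

Encode the counter values $(c_1,c_2,\dots)$ by $2^{c_1}3^{c_2}\cdots$. For the
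counter corresponding to the prime $r$, the operations $c^+$ and $c^-$ become
$n\mapsto rn$ and $rn\mapsto n$. The test $[c>0]$ becomes the identity on $r\Z$,
and $[c=0]$ becomes the identity on each of the other classes modulo $r$.
Reversibility says that these instructions form a machine. The orbit of
$o=(v_*,2^{f(0)})$ is defined in both directions, and it meets $\{v_*\}\times\Z$
exactly in $\{(v_*,2^n):n\in E\}$.
\end{proof}

\begin{lem}[Graded Permutations]\label{lem:graded}
For each $\epsilon>0$ there is a graded machine with $|\log(p_v/q_v)|<\epsilon$ for
all $v$, such that $T$ is a permutation of $S\times\Z$ with a nonrecursive orbit.
\end{lem}

\begin{proof}
Start with the machine of Lemma~\ref{lem:orbit}. Let $M$ be a large common multiple
of the numbers $p,q$ in its instructions, and put $p_v=q_v=M$ for each of its
states.

Consider an instruction $(v,qn+i)\mapsto(w,pn+j)$. Choose a monotone sequence of
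integers $M/q=m_0,m_1,\dots,m_k=M/p$, with $k\ge1$ and with consecutive terms
differing by at most $1$. Introduce states $u_1,\dots,u_k$ with $p_{u_r}=m_{r-1}$
and $q_{u_r}=m_r$, and replace the instruction by the maps
\[(v,qn+i)\mapsto(u_1,n)\mapsto\cdots\mapsto(u_k,n)\mapsto(w,pn+j).\]
Number these maps $0,\dots,k$, and split the $r$-th according to the class of $n$
modulo $m_r$. The pieces are instructions of the form required in a graded machine.
Do this for every instruction. When $M$ is large, all the ratios $p_v/q_v$ are
close to $1$. The new orbit of $o$ is still defined in both directions. It meets
the old states in the old orbit, so it is not recursive.

Next, give each state $v$ a twin $v'$ with $(p_{v'},q_{v'})=(q_v,p_v)$ and with no
instructions. Now $\sum p_v=\sum q_v$. Each instruction uses one class
$\{v\}\times(q_v\Z+i)$ as its domain and one class $\{w\}\times(p_w\Z+j)$ as its
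range, so equally many classes of the two kinds are unused. Match them by further
instructions. This makes $T$ a permutation, and does not alter the orbit of $o$.
\end{proof}

\section{Combining Fibers along Edge Groups}\label{sec:combine}

We use the following without further comment.

\begin{rem}
Wildness passes to f.g.\ overgroups. It also passes from a group $G$ to a finite
index subgroup $G'$. Indeed, if $L\le G$ is f.g., then $L\cap G'$ is f.g., and $L$
is a finite union of cosets $(L\cap G')l_i$. To decide whether $g\in L$, it
suffices to rewrite in the generators of $G'$ those $gl_i^{-1}$ that lie in $G'$,
and test them for membership in $L\cap G'$.
\end{rem}

\begin{lem}[Finite Generation]\label{lem:fg}
Let $G=\langle V,t_1,\dots,t_k\rangle$ with $k\geq 1$, and let $A_i\le V$ satisfy
$t_i^{-1}A_it_i\le V$. Let $G$ act on a set $\Omega$. Suppose each $A_i$ has
finitely many orbits, and each point stabilizer $V_\omega$ is f.g. Then each point
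stabilizer $G_o$ is f.g.
\end{lem}

\begin{proof}
We may assume $\Omega=oG$. Choose representatives $\omega_j=og_j$ of the finitely
many $V$-orbits, with $g_1=1$. For $\omega\in\omega_jV$, choose $g_\omega\in g_jV$
with $og_\omega=\omega$. Let $H\le G_o$ be generated by the subgroups
$g_jV_{\omega_j}g_j^{-1}$ and the elements $g_\omega t_ig_{\omega t_i}^{-1}$, where
for each $i$ the point $\omega$ runs over representatives of the $A_i$-orbits. Then
$H$ is f.g.

Define $\iota\colon\Omega\to H\backslash G$ by $\iota(\omega)=Hg_\omega$. The first
family of generators makes $\iota$ equivariant under $V$. The second gives
$\iota(\omega t_i)=\iota(\omega)t_i$ for each representative $\omega$. Hence for
$a\in A_i$ we have
\[\iota(\omega at_i)=\iota(\omega t_i)\,t_i^{-1}at_i=\iota(\omega)at_i
=\iota(\omega a)t_i .\]
So $\iota$ is $G$-equivariant. As $\iota(o)=H$, we conclude that $G_o=H$.
\end{proof}

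We write the double of $G$ along $C$ as $G*_C\bar G$, where $g\mapsto\bar g$
identifies the two factors.

\begin{lem}[Double Cosets and Doubles]\label{lem:double}
Let $H,C\le G$, and let $L=\langle H,\bar H\rangle\le G*_C\bar G$. For $g\in G$ put
$g^*=g\bar g^{-1}$.
\begin{enumerate}
\item If $g\in HC$ then $g^*\in L$.
\item If $g\notin HC$ then there is a homomorphism $\langle L,g^*\rangle\to\Z$ that
vanishes on $L$ and sends $g^*$ to $1$. In particular $g^*\notin L$.
\end{enumerate}
\end{lem}

\begin{proof}
{\bf (1)}: If $g=hc$ then $g^*=h\bar h^{-1}$.

{\bf (2)}: Let $G$ act on the first coordinate of $(H\backslash G)\times\Z$. Let
$\zeta$ be the permutation that fixes $(Hk,n)$ when $k\in HC$, and sends it to
$(Hk,n+1)$ otherwise. Since $\zeta$ commutes with $C$, the action extends to the
double by letting $\bar k$ act as $\zeta k\zeta^{-1}$. Both $H$ and $\bar H$ fix
every point $(H,n)$. The element $g^*$ acts as $g\zeta g^{-1}\zeta^{-1}$, which
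sends $(H,n)$ to $(H,n+1)$. The action on $\{H\}\times\Z$ gives the homomorphism.
\end{proof}

\begin{thm}[Combining Fibers]\label{thm:main}
Let $(V,\alpha,\beta)$ be flexible, and let $C\le G$ be as in case
\textup{(a)}, \textup{(b)} or \textup{(c)} of Theorem~A. There is a f.g.\ subgroup
$H\le G$ such that $HC$ has unsolvable membership problem in $G$, and
$\langle H,\bar H\rangle$ has unsolvable membership problem in $G*_C\bar G$.
\end{thm}

\begin{proof}
Apply Lemma~\ref{lem:graded} with the constant $\epsilon$ of
Definition~\ref{def:flexible}. Let $O$ be the nonrecursive orbit of $T$, and let
$o\in O$. Write $\chi_v=\chi_{p_v,q_v}$, and let $V$ act on $S\times\Z$ by
\[(v,m)\cdot g=(v,\ m+\chi_v(g)).\]
For $a\in A$ and $b\in B$ we then have
\begin{equation}\label{eq:shift}
\begin{aligned}
(v,\ q_vn+i)\cdot a&=\big(v,\ q_v(n+\alpha(a))+i\big),\\
(w,\ p_wn+j)\cdot b&=\big(w,\ p_w(n+\beta(b))+j\big).
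\end{aligned}
\end{equation}
We extend this to an action of $G$ on a set $\Omega\supseteq S\times\Z$.

In case (a), let $\Omega=S\times\Z$ and let $t$ act as $T$. By \eqref{eq:shift} and
the hypothesis $\beta\circ\theta=\alpha$, the elements $at$ and $t\theta(a)$ act in
the same way. So $G$ acts.

In cases (b) and (c), let $I$ be the set of instructions and let
$\Omega=(S\sqcup I)\times\Z$. For $\kappa\in I$, let $V$ translate
$\{\kappa\}\times\Z$ by means of $\chi_{1,1}$. If $\kappa$ is the instruction
$(v,q_vn+i)\mapsto(w,p_wn+j)$, let $x$ and $y$ make the exchanges
\[(v,\ q_vn+i)\ \overset{x}{\longleftrightarrow}\ (\kappa,n)\
\overset{y}{\longleftrightarrow}\ (w,\ p_wn+j).\]
Since $T$ is a permutation, this defines two involutions of $\Omega$, each
interchanging $S\times\Z$ with $I\times\Z$. By \eqref{eq:shift}, $x$ commutes with
$A$ and $y$ commutes with $B$. So $G$ acts, and $xy$ restricts to $T$ on
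$S\times\Z$.

In every case $oC\cap(S\times\Z)=O$. The groups $A$ and $B$ have finitely many
orbits on $\Omega$, because $\alpha$ and $\beta$ are nonzero. The point stabilizers
in $V$ are kernels of maps $\chi_{p,q}$, and so are f.g. Hence $H=G_o$ is f.g.\ by
Lemma~\ref{lem:fg}.

Suppose membership in $HC$ were solvable. The set $oG\cap(S\times\Z)$ is a union of
finitely many $V$-orbits, each of which is a residue class in some $\{v\}\times\Z$.
For each such orbit, fix an element of $G$ carrying $o$ into it, and an element of
$V$ whose image generates $\chi_v(V)$. From this finite data we can decide whether
a given $\omega\in S\times\Z$ lies in $oG$, and if so compute $g\in G$ with
$og=\omega$. If $\omega\notin oG$ then $\omega\notin O$. Otherwise $\omega\in O$ if
and only if $g\in HC$. Thus $O$ would be recursive, a contradiction.

The assertion about the double now follows from Lemma~\ref{lem:double}.
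\end{proof}

\begin{cor}\label{cor:amalgam}
Let $C\le G$ be as in Theorem~\ref{thm:main}. Let $C'$ be a f.g.\ group containing
$C$, and suppose some $z\in C'-C$ centralizes $C$. Then the subgroup
$\langle G,zGz^{-1}\rangle$ of $G*_CC'$ is the double of $G$ along $C$. Hence
$G*_CC'$ is wild.
\end{cor}

\begin{proof}
The assignments $g\mapsto g$ and $\bar g\mapsto zgz^{-1}$ agree on $C$. They take
reduced words in $G*_C\bar G$ to reduced words in $G*_CC'$, and so define an
embedding.
\end{proof}

\section{One-Relator Groups and Free-by-Cyclic Groups}\label{sec:onerel}

Our fibers are supplied by the following standard observation.

\begin{lem}\label{lem:fiber}
Let $J$ split as a finite graph of groups with infinite cyclic edge groups. Suppose
$\chi\colon J\to\Z$ is nonzero on each edge group, and its restriction to each
vertex group has f.g.\ free kernel. Then $\ker\chi$ is f.g.\ and free.
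\end{lem}

\begin{proof}
The kernel acts on the Bass-Serre tree with trivial edge stabilizers and f.g.\ free
vertex stabilizers. An edge group $J_e$ accounts for $[\chi(J):\chi(J_e)]<\infty$
orbits of edges, so the quotient graph is finite.
\end{proof}

The hyperbolic example starts from a PV-automorphism of $F_3$, of the kind studied
by Stallings and Gersten.

\begin{lem}\label{lem:P}
The group $P=\langle a,e\mid ae^3=ea^3\rangle$ is torsion-free and hyperbolic. The
map $P\to\Z$ sending $a$ and $e$ to $1$ has kernel $F_3$.
\end{lem}

\begin{proof}
Let $\phi$ be the automorphism $f_1\mapsto f_2\mapsto f_3\mapsto f_1f_2f_3$ of
$F_3$, and form its mapping torus with $a^{-1}fa=\phi(f)$. Eliminating $f_2$ and
$f_3$ leaves the relation $a^{-3}f_1=(f_1a^{-1})^3$. Substituting $f_1=e^{-1}a$
turns this into $ae^3=ea^3$. So $P=F_3\rtimes_\phi\Z$. By \cite{Bri}, it is
hyperbolic provided that no nontrivial conjugacy class is $\phi$-periodic.

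The characteristic polynomial of $\phi$ on $\Z^3$ is
$\lambda^3-\lambda^2-\lambda-1$. It has one root outside the unit circle and two
nonzero roots inside. The same holds for each $\phi^k$ with $k\ge1$, so the
characteristic polynomial of $\phi^k$ is irreducible over $\Q$. Hence no power of
$\phi$ preserves the conjugacy class of a proper nontrivial free factor.

By \cite[Thm~4.1]{BH}, if such a $\phi^k$ fixes a nontrivial conjugacy class, then
it is induced by a homeomorphism of a compact surface with one boundary circle.
Since the rank is odd, the surface is nonorientable, and its boundary is nonzero in
homology. Then $\pm1$ is an eigenvalue of $\phi^k$, which is impossible.
\end{proof}

We need the following case of the combination theorem (see \cite{BF}, or
\cite[Cor~B]{BW} with no peripheral subgroups). A finite graph of hyperbolic groups
has hyperbolic fundamental group if, at each vertex, the incident edge groups form
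a malnormal collection of quasiconvex subgroups. In a torsion-free hyperbolic
group, cyclic subgroups form such a collection when their generators are not proper
powers, and no generator is conjugate to another or to the inverse of another.

\begin{thm}[Wild One-Relator Groups]\label{thm:onerel}
The groups $K$ and $\Gamma$ of Main Theorem~B are \{f.g.\ free\}-by-$\Z$, and
$\Gamma$ is hyperbolic. Each has a f.g.\ free subgroup with unsolvable membership
problem.
\end{thm}

\begin{proof}
Let $V$ be one of the groups
\[\langle a,b\mid ab=ba\rangle\qquad\text{or}\qquad
\langle P,b\mid b^{-1}ab=e\rangle,\]
and put
\[G=\langle V,t\mid t^{-1}at=b\rangle,\qquad J=G*_{t=s^2}\langle s\rangle .\]
Eliminating all generators other than $a$ and $s$ shows that $J=K$ in the first
case and $J=\Gamma$ in the second.

\emph{Step 1: Fibers.} For $p,q\ge1$, define $\chi_{p,q}\colon V\to\Z$ by
$a\mapsto q$ and $b\mapsto p$, together with $e\mapsto q$ in the second case. Its
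kernel is f.g.\ and free. This is clear for $\Z^2$, and otherwise follows from
Lemmas~\ref{lem:fiber} and~\ref{lem:P}. So $(V,\alpha,\beta)$ is flexible, where
$A=\langle a\rangle$, $B=\langle b\rangle$ and $\alpha(a)=\beta(b)=1$.

Extend $\chi_{1,1}$ to $J$ by $t\mapsto2$ and $s\mapsto1$. Two more applications of
Lemma~\ref{lem:fiber} show that $J$ is \{f.g.\ free\}-by-$\Z$.

\emph{Step 2: The subgroup.} Apply case (a) of Theorem~\ref{thm:main}, and
Corollary~\ref{cor:amalgam} with $z=s$. We obtain a f.g.\ subgroup
$L=\langle H,sHs^{-1}\rangle$ of $J$ with unsolvable membership problem.

Recall that $H$ is the stabilizer of $o\in\Omega$. Since $\langle a\rangle$ acts
freely on $\Omega$, the group $H$ acts on the Bass-Serre tree of $G$ with trivial
edge stabilizers. Its vertex stabilizers are conjugates of the free groups
$\ker\chi_v$. Thus $H$ is free. The $t$-orbit of $o$ is infinite, so
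$H\cap\langle t\rangle=1$. Normal forms in the double now give $L\cong H*H$.

\emph{Step 3: Hyperbolicity of $\Gamma$.} All the groups involved are torsion-free.
In $P$, the elements $a$ and $e$ both map to $1\in\Z$. So they are not proper
powers, and $a$ is not conjugate to $e^{-1}$. They are not conjugate to each other,
as there is a map $P\to\Z/2$ with $a\mapsto0$ and $e\mapsto1$. Hence $V$ is
hyperbolic.

The elements $a,b\in V$ map to a basis under a homomorphism $V\to\Z^2$, so $G$ is
hyperbolic. Finally, $t$ maps to a generator under a homomorphism $G\to\Z$, so the
double of $G$ along $\langle t\rangle$ is hyperbolic. This double is the index two
subgroup $\langle G,sGs^{-1}\rangle$ of $\Gamma$.
\end{proof}

\begin{cor}\label{cor:effective}
The groups $K$ and $\Gamma$ are coherent but not effectively coherent.
\end{cor}

\begin{proof}
They are coherent by \cite{FH}. Keep the notation above, and suppose $J$ is
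effectively coherent. We may assume that the algorithm returns a presentation on
the given generators. Indeed, using the word problem in $J$, we can search for an
epimorphism from the presented group onto the given subgroup, together with
preimages of the given generators. This epimorphism is an isomorphism, because
\{f.g.\ free\}-by-$\Z$ groups are residually finite, and so their f.g.\ subgroups
are Hopfian.

Given $g\in G$, compute a presentation of $\langle L,g^*\rangle$ on $g^*$ and a
fixed finite generating set of $L$. Killing the generators of $L$ leaves a
presentation with one generator, and we can decide whether it presents the trivial
group. By Lemma~\ref{lem:double}, it does so exactly when $g\in H\langle t\rangle$.
This contradicts Theorem~\ref{thm:main}.
\end{proof}

\begin{rem}
In $K$, put $f_1=b^{-1}a$, $f_2=a^{-2}s^2$ and $f_3=a^{-1}s$. Then $K$ is the
mapping torus, with stable letter $a$, of
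\[f_1\mapsto f_1,\qquad f_2\mapsto f_2f_1,\qquad f_3\mapsto f_2f_3^{-1}.\]
The rank $3$ is optimal, since every $F_2\rtimes\Z$ is a $3$-manifold group and so
is not wild \cite{FW}. In particular $G=\langle a,f_1,f_2\rangle$ is not wild.
Theorem~\ref{thm:main} shows that this $3$-manifold group nevertheless contains a
product $H\langle t\rangle$ of two f.g.\ subgroups with unsolvable membership
problem.
\end{rem}

\begin{exmp}
The hydra groups $G_k$ of \cite{DR} are wild for $k\ge3$. Each contains $G_3$,
which is the mapping torus, with stable letter $a$, of $f_1\mapsto f_1$,
$f_2\mapsto f_2f_1$, $f_3\mapsto f_3f_2$. With $b=af_1^{-1}$ and $t=f_2a^{-1}$, this
is the HNN extension of $G=\langle a,b,t\mid[a,b]=1,\ t^{-1}at=b\rangle$ given by
$f_3^{-1}a^{-1}f_3=t$. It contains $G*_{\langle t\rangle}f_3^{-1}Gf_3$, and
Corollary~\ref{cor:amalgam} applies with $z=f_3^{-1}bf_3$.
\end{exmp}

\section{Right-Angled Artin Groups and Braid Groups}\label{sec:raag}

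The right-angled Artin group $A(\Delta)$ is generated by the vertices of the finite
simplicial graph $\Delta$, subject to the relations that adjacent vertices commute.
An induced subgraph $\Delta'$ gives a subgroup $A(\Delta')\le A(\Delta)$.

\begin{thm}[Characterizing Wild Right-Angled Artin Groups]\label{thm:raag}
$A(\Delta)$ is wild if and only if $\Delta$ is not chordal.
\end{thm}

\begin{proof}
If $\Delta$ is chordal, then every f.g.\ subgroup has solvable membership problem
by \cite{KWM}. For the converse, it suffices to treat a cycle of length $n\ge4$.
When $n=4$ the group is $F_2\times F_2$, which is wild by \cite{Mih}.

Let $n\ge5$, and name the vertices in cyclic order $z,x,a_1,\dots,a_k,y$, where
$k=n-3\ge2$. Let $V=\langle a_1,\dots,a_k\rangle$, $A=\langle a_1\rangle$ and
$B=\langle a_k\rangle$, with $\alpha(a_1)=\beta(a_k)=1$. Define $\chi_{p,q}$ by
sending $a_1$ to $q$, sending $a_k$ to $p$, and sending each other $a_i$ to $1$.
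The group $V$ is obtained by amalgamating the groups
$\langle a_i,a_{i+1}\rangle\cong\Z^2$ along the $\langle a_i\rangle$. So
$\ker\chi_{p,q}$ is f.g.\ by Lemma~\ref{lem:fiber}, and $(V,\alpha,\beta)$ is
flexible.

The subgroups $G=\langle V,x,y\rangle$ and $C=\langle x,y\rangle$ are as in case
(b) of Theorem~A, and $A(\Delta)=G*_C(C\times\langle z\rangle)$. This group is wild
by Corollary~\ref{cor:amalgam}.
\end{proof}

By a theorem of Droms \cite{Droms}, the wild right-angled Artin groups are thus
exactly the incoherent ones.

\begin{cor}
$B_n$ is wild if and only if $n\ge4$. The group $\Aut(F_2)$ is wild.
\end{cor}

\begin{proof}
Let $M$ be the pure mapping class group of the sphere with five punctures. Arrange
the punctures on the equator, and for $i\in\Z/5$ let $c_i$ bound a neighborhood of
the arc joining punctures $i$ and $i+1$. Distinct curves $c_i,c_j$ can be made
disjoint exactly when $j=i\pm2$, so their disjointness graph is a pentagon. High
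powers of the Dehn twists about finitely many distinct curves generate the
right-angled Artin group on the disjointness graph \cite[Thm~1.1]{Kob}. Hence $M$
is wild.

The pure braid group on four strands is $M\times\Z$, where the second factor is the
center of $B_4$ \cite[Ch~9]{FM}. So $B_n$ is wild for $n\ge4$. Moreover $M$ embeds
in the quotient of $B_4$ by its center, which embeds in $\Aut(F_2)$ by \cite{DFG}.
For $n\le3$, the group $B_n$ is virtually $1$, $\Z$ or $F_2\times\Z$, and these are
not wild by Theorem~\ref{thm:raag}.
\end{proof}

\section{Lattices in Real Hyperbolic Space}\label{sec:lattice}

Let $k\subset\mathbb R$ be a totally real number field with ring of integers
$\mathcal O$. Let $Q$ be a quadratic form over $k$ of signature $(n,1)$ that is
definite under every other embedding of $k$. The group
$\Lambda=\mathrm O^+(Q;\mathcal O)$ of integral isometries preserving $\HH^n$ is a
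lattice. The lattices commensurable with such a $\Lambda$, up to conjugacy, are the
\emph{arithmetic lattices of simplest type}.

We call a totally geodesic subspace of $\HH^n$ \emph{anisotropic} if it comes from
a $k$-subspace on which $Q$ has no nontrivial zero. Its stabilizer in $\Lambda$
then acts cocompactly on it (see \cite{Witte}).

We will use the following facts about the fundamental group $V$ of a closed
hyperbolic $3$-manifold.
\begin{enumerate}[(F1)]
\item $V$ has a finite index subgroup that maps onto $\Z$ with kernel a closed
surface group, and in which every quasiconvex subgroup is separable and is a
retract of a finite index subgroup \cite{Agol,HW}.
\item If all quasiconvex subgroups of $V$ are separable, then each double coset
$SgS'$ of quasiconvex subgroups is closed in the profinite topology \cite{Min}.
\item If $A,B\le V$ are quasiconvex and $A\cap B=1$, then there are finite index
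subgroups $A'\le A$ and $B'\le B$ such that $\langle A',B'\rangle$ is quasiconvex
and is the free product $A'*B'$. This follows from \cite{Git} and residual
finiteness.
\item If $\chi_0\colon V\to\Z$ is nonzero and has f.g.\ kernel, then so does every
$\chi\colon V\to\Z$ whose direction in $H^1(V;\mathbb R)$ is sufficiently close to
that of $\chi_0$ \cite{BNS}.
\end{enumerate}

Isometries act on the left in this section. We write $\pi_Y$ for the nearest point
projection to a closed convex set $Y\subset\HH^4$. Fix $\delta>0$ such that, for
every such $Y$, the geodesic $[\xi,\eta]$ passes within $\delta$ of $Y$ whenever
$\dist(\pi_Y\xi,\pi_Y\eta)>\delta$.

\begin{lem}[Chains do not Close]\label{lem:chain}
There is no periodic sequence $(Y_i)_{i\in\Z}$ of nonempty closed convex subsets of
$\HH^4$ with $\dist(\pi_{Y_i}Y_{i-1},\,\pi_{Y_i}Y_{i+1})>2\delta$ for all $i$.
\end{lem}

\begin{proof}
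Suppose there is one, and let $\xi\in\pi_{Y_0}Y_1$. We claim that $\pi_{Y_i}\xi$
lies within $\delta$ of $\pi_{Y_i}Y_{i-1}$ for all $i\ge1$. This is clear for
$i=1$. Assume it for $i$, and let $\eta=\pi_{Y_{i+1}}\xi$. Then
$\dist(\pi_{Y_i}\xi,\pi_{Y_i}\eta)>\delta$, so some point of $[\xi,\eta]$ is within
$\delta$ of $Y_i$. The map $\pi_{Y_{i+1}}$ sends that point to $\eta$ and is
$1$-Lipschitz, so the claim holds for $i+1$.

Taking $i$ to be a period, we find that $\xi$ is within $\delta$ of
$\pi_{Y_0}Y_{-1}$. This contradicts the hypothesis.
\end{proof}

\begin{thm}[Wild Lattices]\label{thm:lattice}
For $n\ge4$, every arithmetic lattice of simplest type in $\Isom(\HH^n)$ is wild.
\end{thm}

\begin{proof}
Wildness is a commensurability invariant, so it suffices to treat $\Lambda$ when
$Q$ is diagonal. By passing to a subform, we may assume $n=4$. We will embed in
$\Lambda$ a group to which Corollary~\ref{cor:amalgam} applies.

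\emph{Step 1: Three reflections.} Changing the sign of one coordinate gives a
reflection in $\Lambda$, provided its coefficient in $Q$ is positive. Let $x$ and
$z$ be two such reflections. Their mirrors $M_x$ and $M_z$ are orthogonal. The
centralizer of $z$ acts as a lattice on $M_z$, so it contains a loxodromic $\gamma$
with neither fixed point in $\partial M_x$. For large $N$, the reflection
$y=\gamma^Nx\gamma^{-N}$ commutes with $z$ and has
$\partial M_y\cap\partial M_x=\emptyset$.

Choose coordinates $u=(u_1,u_2,u_3)$ on $\partial\HH^4=\mathbb R^3\cup\{\infty\}$ so
that, for some $R>1$,
\[\partial M_x=\{|u|=1\},\qquad \partial M_y=\{|u|=R\},\qquad
\partial M_z=\{u_3=0\}\cup\{\infty\}.\]
On the function $\tau=\log_R|u|$, the reflection $x$ acts by $\tau\mapsto-\tau$,
and $y$ acts by $\tau\mapsto2-\tau$. Both preserve the sign of $u_3$. Thus
$D=\langle x,y,z\rangle$ is $(\Z/2*\Z/2)\times\Z/2$.

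\emph{Step 2: A hyperplane.} Anisotropic hyperplanes exist. When $k\ne\Q$, the form
$Q$ itself has no nontrivial zero over $k$. When $k=\Q$, Meyer's theorem gives
$Q\cong\langle1,-1\rangle\perp Q_3$ with $Q_3$ positive definite. By Hilbert
reciprocity, $Q_3$ is anisotropic over some $p$-adic field. It therefore omits a
square class there, and so fails to represent some positive rational $c$. Since
$\langle1,-1\rangle\cong\langle c,-c\rangle$, the form $Q$ has the anisotropic
subform $\langle-c\rangle\perp Q_3$.

Orthogonal groups are generated by reflections, so $\mathrm O(Q;k)$ is dense in
$\mathrm O(Q;\mathbb R)$. Hence anisotropic hyperplanes are dense among all
hyperplanes. Choose one, $\Pi$, whose boundary is close to the sphere with diameter
from $(0,0,R^{-1/4})$ to $(0,0,R^{5/4})$. We can then assume that $\Pi$ crosses
$M_x$ and $M_y$, and that
\[\partial\Pi\subset\{u_3>0,\ -\tfrac12<\tau<\tfrac32\}.\]
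It follows that $d\,\partial\Pi\cap\partial\Pi=\emptyset$ for all
$d\in D-\{1,x,y\}$. In particular $x\Pi$ and $y\Pi$ are disjoint. As each of them
meets $\Pi$, neither equals $\Pi$. So they cross $\Pi$ along the planes
\[Z_x=\Pi\cap M_x\qquad\text{and}\qquad Z_y=\Pi\cap M_y .\]
Fix a point $\xi_0\in\Pi$, and put $Z_d=\{\xi_0\}$ for $d\in D-\{1,x,y\}$. Note that
$Z_{d^{-1}}=Z_d$. There is $r>0$ such that
\begin{equation}\label{eq:proj}
\pi_\Pi(d\Pi)\text{ lies in the $r$-neighborhood of $Z_d$, for all }d\in D-\{1\}.
\end{equation}
For $d=x,y$, this holds because $d\Pi$ crosses $\Pi$ along $Z_d$ at a nonzero
angle. The remaining translates of $\Pi$ accumulate only at $0$ and $\infty$. So
the closure of their union in $\HH^4\cup\partial\HH^4$ misses $\partial\Pi$, and has
bounded projection to $\Pi$.

\emph{Step 3: A fibered subgroup.} Let $\Lambda(3)$ be the congruence subgroup of
level $3$. If a root of unity $\zeta$ is an eigenvalue of one of its elements, then
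$(\zeta-1)/3$ is an algebraic integer whose conjugates all have modulus less than
$1$. So $\zeta=1$. In particular $\Lambda(3)$ is torsion-free.

Let $V_0$ be the stabilizer of $\Pi$ in $\Lambda(3)$, and let $A_0,B_0\le V_0$ be the
stabilizers of $Z_x,Z_y$. These three subspaces are anisotropic. So $V_0$ is a
closed hyperbolic $3$-manifold group, and $A_0,B_0$ are quasiconvex closed surface
subgroups. They have disjoint limit sets, so $A_0\cap B_0=1$.

An element of $A_0$ preserves the normal line of $\Pi$ in $\mathbb R^{5}$, and also
the normal line of $Z_x$ within the span of $\Pi$. As $-1$ is not an eigenvalue, it
fixes both lines pointwise. Their span contains the normal vector of $M_x$. Hence
$A_0$ commutes with $x$, and likewise $B_0$ commutes with $y$.

For a subgroup $V_i\le V_0$, write $A_i=A_0\cap V_i$ and $B_i=B_0\cap V_i$. Let $V_1$
and $\chi_0\colon V_1\to\Z$ be given by (F1). Then $\chi_0$ is nonzero on $A_1$.
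Otherwise the closed surface group $A_1$ would have finite index in the closed
surface group $\ker\chi_0$, whose limit set is all of $\partial\Pi$. Likewise
$\chi_0$ is nonzero on $B_1$.

By (F3) and (F1), there are finite index subgroups $A'\le A_1$, $B'\le B_1$ and
$V_2\le V_1$, and a retraction $\rho\colon V_2\to A'*B'$. If $a\in A_2$ then
$a^m\in A'$ for some $m\ge1$, so $\rho(a)=a$ by uniqueness of roots in $V_2$. Thus
$a$ is an element of $A'*B'$ with a power in $A'$, and so $a\in A'$. Hence
$A_2=A'$, and similarly $B_2=B'$. Projecting to the free factors gives retractions
\[\rho_A\colon V_2\to A_2,\qquad\rho_B\colon V_2\to B_2,\qquad
\text{with }\rho_A(B_2)=\rho_B(A_2)=1 .\]

\emph{Step 4: Separating the planes.} Let $Z,Z'$ range over $Z_x$, $Z_y$ and
$\{\xi_0\}$, and let $S,S'\in\{A_2,B_2,1\}$ be their stabilizers in $V_2$. By
cocompactness, the elements $g\in V_2$ with $\dist(Z,gZ')\le2r+2\delta$ form finitely
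many double cosets $SgS'$. By (F2), some finite index subgroup $U\le V_2$ misses
each of these double cosets that does not contain $1$. Put
\[V=U\cap\rho_A^{-1}(U)\cap\rho_B^{-1}(U),\qquad A=A_2\cap V,\qquad B=B_2\cap V .\]
Note that $A=A_2\cap U$ and $B=B_2\cap U$. Applying $\rho_A$ and $\rho_B$ shows that
$V\cap A_2B_2=AB$ and $V\cap B_2A_2=BA$. Write $S_x=A$ and $S_y=B$, and write
$S_d=1$ for the other $d\in D-\{1\}$. Then $S_d$ commutes with $d$, and for
$d,d'\in D-\{1\}$ we have
\begin{equation}\label{eq:far}
\dist(Z_d,\,gZ_{d'})>2r+2\delta\qquad\text{for all }g\in V-S_dS_{d'} .
\end{equation}

Let $\alpha=\chi_0|_A$ and $\beta=\chi_0|_B$, both of which are nonzero. The
homomorphism
\[\chi_{p,q}=q\chi_0+(p-q)\,\chi_0\circ\rho_B\colon V\to\Z\]
restricts to $q\alpha$ on $A$ and to $p\beta$ on $B$. By (F4), its kernel is f.g.\
when $p/q$ is close to $1$. So $(V,\alpha,\beta)$ is flexible. Let $C\le G$ be as in
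case (c) of Theorem~A. By Corollary~\ref{cor:amalgam}, the group
\[J=G*_C\big(C\times\langle z\mid z^2\rangle\big)
=\langle V,D\mid[x,A]=[y,B]=1\rangle\]
is wild.

\emph{Step 5: The natural map $J\to\Lambda$ is injective.} Otherwise, choose a
nontrivial element $g_1d_1\cdots g_md_m$ of the kernel, with $g_i\in V$ and
$d_i\in D$, and with $m\ge1$ minimal. If $m=1$ then $d_1\Pi=\Pi$, which forces
$d_1=1$ and then $g_1=1$. So $m\ge2$.

Read the indices modulo $m$. Since the kernel is normal, we may permute the word
cyclically. Each $d_i$ is nontrivial, for otherwise $g_i$ and $g_{i+1}$ could be
combined. Moreover $g_i\notin S_{d_{i-1}}S_{d_i}$. Indeed, if $g_i=hh'$ with
$h\in S_{d_{i-1}}$ and $h'\in S_{d_i}$, then $d_{i-1}g_id_i=h(d_{i-1}d_i)h'$, and $m$
could again be decreased.

Let $w_i=g_1d_1\cdots g_id_i\in\Lambda$ and $Y_i=w_i\Pi$. Since $w_m=1$, these
sequences extend periodically to all $i\in\Z$. The isometry $w_{i-1}^{-1}$ carries
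$Y_{i-2}$, $Y_{i-1}$, $Y_i$ to $d_{i-1}^{-1}\Pi$, $\Pi$, $g_id_i\Pi$. By
\eqref{eq:proj}, the projections to $\Pi$ of the first and last of these lie within
$r$ of $Z_{d_{i-1}}$ and of $g_iZ_{d_i}$ respectively. By \eqref{eq:far}, they are
more than $2\delta$ apart. This contradicts Lemma~\ref{lem:chain}.

Thus $\Lambda$ contains the wild group $J$.
\end{proof}

Arithmeticity served only to supply the reflections and the cocompact hyperplane.
We expect that the conclusion does not depend on it:

\begin{conj}
For $n\ge4$, every lattice in $\Isom(\HH^n)$ is wild.
\end{conj}

We end by returning to the proposal in \cite{BW} to approach tameness through a
hierarchy. The index two subgroup of $\Gamma$ used above is obtained from the
hyperbolic mapping torus $P$ by three splittings along malnormal cyclic subgroups.
Every group along the way is hyperbolic and coherent, and yet the last one is wild.
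So an inductive proof of tameness must use properties of $3$-manifolds beyond
coherence and the malnormality and quasiconvexity of the edge groups.

\end{document}
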